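\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Y}{\mathcal Y}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\vac}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Bimodules of formal vertex operators, rigidity\\[3pt]
and complete reducibility}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
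\end{center}

\begin{abstract}
We study Huang's problem of detecting the complete reducibility of
modules for a vertex operator algebra $V$ by cohomology. Using Li's
nonlocal vertex algebras of formal vertex operators, we disprove the
conjecture of Huang and Qi on this problem: every $V$ with nonzero
conformal vector has a grading-restricted bimodule whose first
cohomology is not given by zero modes. We then give a correct
criterion. To modules $W_1,W_2$ we attach a bimodule $\HH(W_1,W_2)$ of
formal vertex operators, and for $V$ simple, self-dual, $C_2$-cofinite
and of CFT type we prove that
$H^1(V,\HH(W_1,W_2))\simeq\Ext^1_V(W_1,W_2)$. For this we prove the
rigidity conjecture for the module category of such a vertex operator
algebra, with no assumption of semisimplicity. Both results extend
beyond $C_2$-cofiniteness, to $C_1$-cofinite modules with
$C_1$-cofinite contragredients.
\end{abstract}

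\section{Introduction}

Complete reducibility of modules is the main hypothesis in much of the
theory of vertex operator algebras, and it is usually the hardest one
to verify. For an associative algebra $A$ it is governed by Hochschild
cohomology, through the isomorphism
\begin{equation}\label{eHoch}
H^1(A,\Hom_\C(W_1,W_2))\simeq \Ext^1_A(W_1,W_2).
\end{equation}
In particular, a finite-dimensional complex algebra is semisimple
exactly when its first cohomology vanishes for all bimodules. The
problem of finding a criterion of this kind for vertex operator
algebras was raised by Huang (see \cite{h-open}).

The closest earlier work is that of Huang and Qi \cite{hq}. A bimodule
$M$ for a vertex operator algebra $V$ has a left and a right vertex
operator map, which need not be related by skew symmetry. The first
cohomology $H^1(V,M)$ consists of derivations modulo inner derivations.
It can be nonzero for rational $V$, because zero modes of weight one
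vectors give a subspace $Z^1(V,M)$. Huang and Qi proved that if
\begin{equation}\label{eHQ}
H^1(V,M)=Z^1(V,M)\quad\mbox{for every $\Z$-graded bimodule }M,
\end{equation}
then every module satisfying a certain composability condition is
completely reducible. They conjectured that the converse is true. Qi
\cite{qi} verified the equality for large classes of modules, viewed as
bimodules, over the rational affine, Virasoro and lattice vertex
operator algebras.

Our approach rests on an idea of Li \cite{li-nonlocal} (cf.\
\cite{li-g1}). One starts with formal vertex operators on a vector
space $W$ and lets them generate the algebraic structure. The product
of $a(x)$ and $b(x)$ is obtained from $a(x_1)b(x_2)$ alone, by clearing
the poles and expanding, so that locality is never needed. For us the
point is that a constant operator such as $L(0)^2$ then becomes a
legitimate vertex operator. Constant operators are what give the inner
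derivations in (\ref{eHoch}).

We first use this idea to show that the conjecture of Huang and Qi is
false. For every $V$ with conformal vector $\omega\ne0$, the commutator
with $L(0)^2$ gives a derivation into a grading-restricted bimodule
$M$, isomorphic to $V^{\oplus5}$ as a left module, whose class is not
in $Z^1(V,M)$ (Theorem \ref{tcounter}). Thus (\ref{eHQ}) holds for no
such vertex operator algebra, rational or not.

The same idea leads to a replacement. We let $\HH(W_1,W_2)$ be the span
of the homogeneous formal vertex operators from $W_1$ to $W_2$ that are
compatible with those of $V$. This is a bimodule, and for every $V$
there is an injective map
$$H^1(V,\HH(W_1,W_2))\longrightarrow \Ext^1_V(W_1,W_2).$$
Suppose now that $V$ is simple, self-dual and of CFT type. We prove
that the map is bijective if $W_1$, its contragredient $W_1'$, and
$W_2$ are $C_1$-cofinite (Theorem \ref{text}). No composability is
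assumed. If $V$ is also $C_2$-cofinite, this applies to all modules,
and we obtain necessary and sufficient cohomological conditions for
rationality. We also show that such a $V$ is rational as soon as
$H^1(V,W)=Z^1(V,W)$ for all {\em modules} $W$ (Theorem
\ref{tcriterion}).

Surjectivity depends on a second problem. It has been conjectured (see
\cite{h-open}) that the module category of a simple, self-dual,
$C_2$-cofinite vertex operator algebra of CFT type is rigid. Huang
\cite{h-rigid} proved this in the rational case. In the nonsemisimple
case it was proved for examples such as the triplet algebras \cite{tw},
under a condition on the modular transform of the character
\cite{mcrae}, and for certain extensions and subalgebras \cite{cmsy}.
We prove the conjecture. More generally, without $C_2$-cofiniteness, we
prove that a module $X$ is rigid whenever $X$ and $X'$ are
$C_1$-cofinite (Theorem \ref{trigid}).

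This proof compares $n!$ with the exponential growth of spaces of
homomorphisms. That comparison is due to Etingof and Penneys \cite{ep},
who used it to prove rigidity for semisimple braided categories. Here
we use it to obtain an exchange relation, and from the relation we
construct the coevaluation, whose existence is the difficulty in the
nonsemisimple case. We know of no earlier proof in this generality. We
do not decide whether the contragredient of a $C_1$-cofinite module is
automatically $C_1$-cofinite.

Here is the plan of the paper. In Section 2 we construct
$\HH(W_1,W_2)$ and the injective map above. In Section 3 we disprove
the conjecture of Huang and Qi. In Section 4 we prove rigidity. In
Section 5 we prove surjectivity and derive the criteria for
rationality.

\section{Bimodules of compatible formal vertex operators}

In this section we recall Li's construction, use it to define the
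bimodule $\HH(W_1,W_2)$, and relate derivations to extensions.

Throughout, $V=\bigoplus_{n\in\Z}V_{(n)}$ is a vertex operator algebra
over $\C$ with conformal vector $\omega$, and formal calculus is as in
\cite{ll}. A {\em weak module} is a module for $V$ as a vertex algebra.
A {\em module} is a weak module that is a direct sum of
finite-dimensional generalized $L(0)$-eigenspaces $W_{[h]}$, with
$W_{[h-n]}=0$ for each $h$ and all large integers $n$. The groups
$\Ext^1_V$ are taken in the category of modules.

A {\em nonlocal vertex algebra} is defined like a vertex algebra, with
the Jacobi identity replaced by weak associativity. Its translation
operator is $\D a=a_{-2}\vac$. For a vector space $W$ set
$\E(W)=\Hom(W,W((x)))$.

\begin{de}
A sequence $(a_1(x),\dots,a_r(x))$ in $\E(W)$ is {\em compatible} if
for some $k\ge0$,
$$\prod_{i<j}(x_i-x_j)^k\,a_1(x_1)\cdots a_r(x_r)
\in\Hom(W,W((x_1,\dots,x_r))).$$
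A subset is compatible if all finite sequences in it are. For a
compatible pair, with $k$ as above, set
\begin{equation}\label{eYE}
Y_\E(a,z)b=\sum_{n\in\Z}(a_nb)\,z^{-n-1}
=z^{-k}\left((x_1-x)^ka(x_1)b(x)\right)\big|_{x_1=x+z}.
\end{equation}
\end{de}

The next theorem is due to Li. See Proposition 2.18, Theorem 2.17,
Proposition 2.22 with Corollary 5.4, and Lemma 3.2 in the arXiv version
of \cite{li-nonlocal}, where we take all polynomials to be powers of
$x_1-x_2$, and see also \cite{li-g1}.

\begin{thm}\label{tLi}
(a) If $(a,b)$ and $(\psi_1,\dots,\psi_r,a,b,\phi_1,\dots,\phi_s)$ are
compatible, then so is
$(\psi_1,\dots,\psi_r,a_nb,\phi_1,\dots,\phi_s)$ for every $n\in\Z$.

(b) A compatible subspace of $\E(W)$ that contains $1_W$ and is closed
under the products $a_nb$ is a nonlocal vertex algebra, with $\D=d/dx$.

(c) A linear map $Y_W:V\to\E(W)$ with $Y_W(\vac,x)=1_W$ is a weak
module structure if and only if, for all $u,v\in V$, the pair
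$(Y_W(u,x),Y_W(v,x))$ is compatible and
$Y_W(Y(u,z)v,x)=Y_\E(Y_W(u,x),z)Y_W(v,x)$.

(d) A set of pairwise local elements of $\E(W)$ is compatible.
\end{thm}

Let $(a,b)$ be compatible, let $f,g\in\C[x,x^{-1}]$ and let
$T\in\End W$. From (\ref{eYE}) we read off
\begin{gather}
Y_\E(fa,z)(gb)=f(x+z)g(x)\,Y_\E(a,z)b,\label{escalar}\\
Y_\E(Ta,z)b=T\,Y_\E(a,z)b,\qquad
Y_\E(a,z)(bT)=(Y_\E(a,z)b)\,T.\label{econst}
\end{gather}
If $(aT,b)$ is compatible as well, then
$Y_\E(aT,z)b=Y_\E(a,z)(Tb)$, and therefore
\begin{equation}\label{ead}
[T,Y_\E(a,z)b]=Y_\E([T,a],z)b+Y_\E(a,z)[T,b].
\end{equation}

\begin{de}\label{dbimodule}
A {\em $V$-bimodule} is a $\Z$-graded space $M$ with a nonlocal vertex
algebra structure on $V\oplus M$ in which $V$ is a subalgebra, $M$ is a
two-sided ideal of square zero, and $\wt a_nb=\wt a+\wt b-n-1$. A {\em
derivation} is a weight-preserving linear map $F:V\to M$ such that
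$$F(Y(u,z)v)=Y(F(u),z)v+Y(u,z)F(v)\quad\mbox{for }u,v\in V.$$
The {\em inner} derivations are the maps
$\iota_m(v)=v_{-1}m-m_{-1}v$, where $\wt m=0$ and $\D m=0$. We write
$H^1(V,M)$ for the space of derivations modulo inner derivations, and
$Z^1(V,M)$ for the subspace of classes of those derivations that have
the form $v\mapsto w_0v$ with $w\in M$ of weight one.
\end{de}

\begin{rem}\label{rHQ}
In \cite{hq} bimodules are also required to have weights bounded below
and to satisfy rationality and pole-order conditions. Moreover, the
vectors $w$ used for $Z^1$ are subject to a further condition, so the
subspace considered there is contained in ours. We shall check the
additional requirements for the bimodule of Section 3.
\end{rem}

A module $W$ with integral weights is a bimodule under
$Y(w,z)v=e^{zL(-1)}Y_W(v,-z)w$, and then $V\oplus W$ is a vertex
algebra \cite{li-form}. In this case inner derivations vanish, and
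$w_0$ is a derivation for every $w\in W_{[1]}$.

Let $W_1,W_2$ be modules and set $W=W_1\oplus W_2$. We regard
$\Hom(W_1,W_2((x)))$ as a subspace of $\E(W)$ whose elements annihilate
$W_2$. We say that $\phi(x)=\sum\phi_nx^{-n-1}$ has weight $k\in\Z$ if
$\phi_nW_{[h]}\subset W_{[h+k-n-1]}$ for all $h$ and $n$.

\begin{de}
Let $\HH(W_1,W_2)$ be the span of the homogeneous elements $\phi(x)$ of
$\Hom(W_1,W_2((x)))$ such that
$$(Y_W(u^1,x),\dots,Y_W(u^r,x),\phi(x),Y_W(v^1,x),\dots,Y_W(v^s,x))$$
is compatible for all $r,s\ge0$ and all $u^i,v^j\in V$.
\end{de}

Multiplication by $x$ preserves this space and lowers weights by one,
so its weights are not bounded below unless it is zero.

\begin{prop}\label{pbimodule}
The space $\HH=\HH(W_1,W_2)$ is a $V$-bimodule under $Y_\E$.
\end{prop}

\begin{proof}
A product of elements of $Y_W(V)\cup\HH$ with two factors in $\HH$ is
zero. Hence $Y_W(V)\oplus\HH$ is a compatible subspace of $\E(W)$. It
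is closed by Theorem \ref{tLi} (a), (c), since (\ref{eYE}) respects
weights. By Theorem \ref{tLi} (b) it is a nonlocal vertex algebra, in
which $\HH$ is an ideal of square zero. We pull back this structure
along $V\to Y_W(V)$.
\end{proof}

\begin{prop}\label{pinjective}
A weight-preserving linear map $F:V\to\HH(W_1,W_2)$ is a derivation if
and only if $Y_W(v,x)+F(v)(x)$ defines a module structure on
$W_1\oplus W_2$. Denote this extension of $W_1$ by $W_2$ by $U_F$. Then
$F\mapsto U_F$ induces an injective linear map
\begin{equation}\label{emap}
H^1(V,\HH(W_1,W_2))\longrightarrow\Ext^1_V(W_1,W_2).
\end{equation}
\end{prop}

\begin{proof}
The operators $Y_W(v,x)+F(v)(x)$ form a compatible set. The identity in
Theorem \ref{tLi} (c) for them is the derivation identity for $F$, and
it implies $F(\vac)=0$. The new operator $L(0)$ preserves each
$(W_1)_{[h]}\oplus(W_2)_{[h]}$ and is triangular there, so the
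generalized eigenspaces are unchanged. This proves the first assertion.
Addition of derivations corresponds to the Baer sum.

The extension $U_F$ splits if and only if there is a weight-preserving
linear map $T:W_1\to W_2$ with
\begin{equation}\label{esplit}
F(v)(x)=Y_{W_2}(v,x)T-TY_{W_1}(v,x)\quad\mbox{for }v\in V,
\end{equation}
the splitting being $w\mapsto w-Tw$. As $\D=d/dx$, the inner
derivations are the maps (\ref{esplit}) for which the constant series
$T$ lies in $\HH(W_1,W_2)$. We show that this condition follows from
(\ref{esplit}). Moving $T$ to the left, we get
\begin{align*}
&Y_W(u^1,x_1)\cdots Y_W(u^r,x_r)\,T
=T\,Y_W(u^1,x_1)\cdots Y_W(u^r,x_r)\\
&\qquad+\sum_{i=1}^rY_W(u^1,x_1)\cdots F(u^i)(x_i)\cdots Y_W(u^r,x_r).
\end{align*}
After multiplication on the right by further vertex operators of $V$,
each term on the right-hand side is, apart from the initial factor $T$,
the product of a compatible sequence. Thus $T\in\HH(W_1,W_2)$, and
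$U_F$ splits exactly when $F$ is inner.
\end{proof}

\section{Derivations that are not given by zero modes}

In this section we adjoin the grading operator to the vertex operators
of $V$. Inside the resulting nonlocal vertex algebra we find a
counterexample to the conjecture of Huang and Qi.

Let $\lambda$ be an indeterminate. Consider the weak module
$W=V\otimes\C[\lambda]$ and the constant operator $\xi=L(0)+\lambda$.
For $v\in V$ and $n\ge0$ we write $t^nv$ for $x^nY_W(v,x)\in\E(W)$, and
we denote the span of these elements by $A$. If $a(t),b(t)\in V[t]$,
the operator $a+b\xi$ sends $\vac$ to $e^{xL(-1)}(a(x)+\lambda b(x))$.
Hence $A\simeq V[t]$, and the sum $A+A\xi$ is direct.

The elements of $A$ are pairwise local, and by (\ref{escalar}),
\begin{equation}\label{eA}
Y_\E(t^mu,z)(t^nv)=(t+z)^mt^n\,Y(u,z)v.
\end{equation}
Thus $A$ is a vertex algebra, the tensor product of $V$ with the
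commutative vertex algebra $(\C[t],d/dt)$. Its vertex operators are
$\C[t]$-linear. The map $\theta=[\xi,\cdot\,]$ preserves $A$, since
\begin{equation}\label{etheta}
\theta(t^nv)=t^n\left(L(0)v+tL(-1)v\right).
\end{equation}
By (\ref{ead}), it is a $\C[t]$-linear derivation of $A$.

\begin{lem}\label{lB}
The space $B=\sum_{j\ge0}A\xi^j$ is a nonlocal vertex algebra. For
$a,b\in A$,
\begin{equation}\label{eB}
Y_\E(a,z)(b\xi)=(Y_\E(a,z)b)\xi,\qquad
Y_\E(a\xi,z)b=(Y_\E(a,z)b)\xi+Y_\E(a,z)\theta(b).
\end{equation}
\end{lem}

\begin{proof}
In a product of elements of $B$ we can move every $\xi$ to the right by
the rule $\xi b=b\xi+\theta(b)$. So $B$ is compatible because $A$ is.
The same rule and (\ref{econst}) show that $B$ is closed and give
(\ref{eB}). Now Theorem \ref{tLi} (b) applies.
\end{proof}

Give $t$ the weight $-1$ and $\xi$ the weight $0$, and set
\begin{equation}
M=(V\oplus tV\oplus t^2V)\oplus(V\oplus tV)\xi\subset B.
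\end{equation}

\begin{lem}\label{lM}
The space $M$ is a $V$-bimodule with finite-dimensional weight spaces
and with weights bounded below. The matrix coefficients of products of
vertex operators of $V\oplus M$ are expansions of rational functions
with poles only at $z_i=0$ and $z_i=z_j$. The order of each pole is
bounded in terms of the two vectors involved.
\end{lem}

\begin{proof}
By (\ref{eA})--(\ref{eB}), $M$ is stable under left and right products
with $V$, so it is a bimodule. As a graded space it is a sum of five
shifted copies of $V$. The same formulas express a matrix coefficient
with one entry from $M$ as a finite combination, with polynomial
coefficients, of correlation functions of $V$. In these, the entry from
$M$ is replaced by one of its five components, and at most one other
entry $v$ is replaced by $L(0)v$ or $L(-1)v$. The assertions now follow
from the corresponding properties of $V$.
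\end{proof}

Thus $M$ meets the requirements mentioned in Remark \ref{rHQ}. The main
result of this section is the following:

\begin{thm}\label{tcounter}
Let $V$ be any vertex operator algebra with $\omega\ne0$. Then
$$F(v)=[\xi^2,Y_W(v,x)]=2\theta(v)\xi+\theta^2(v)$$
defines a derivation $F:V\to M$ that is not of the form $\iota_m+w_0$
with $\iota_m$ inner and $w\in M$. In particular,
$H^1(V,M)\ne Z^1(V,M)$.
\end{thm}

\begin{proof}
By (\ref{etheta}), $F$ preserves weights and takes values in $M$. It is
a derivation by Lemma \ref{lB} and (\ref{ead}).

Suppose that $F=\iota_m+w_0$, and write $m=p\xi+q$ and $w=a\xi+b$ with
$p,q,a,b\in A$. From $\D m=0$ we get $\D p=0$, so $p$ is central in the
vertex algebra $A$. By (\ref{eB}), the coefficient of $\xi$ in
$\iota_m(v)$ is $v_{-1}p-p_{-1}v=0$. Hence $\iota_m$ is a derivation
from $V$ to $A$. Again by (\ref{eB}),
$$w_0v=(a_0v)\xi+a_0\theta(v)+b_0v.$$
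Comparing the coefficients of $\xi$ gives $a_0=2\theta$ on $V$, and
hence on $A$, since both maps are $\C[t]$-linear. Comparing the
remaining terms then gives
$$\theta^2(v)=\iota_m(v)+2\theta^2(v)+b_0v\quad\mbox{for }v\in V.$$
The zero mode $b_0$ is a derivation of the vertex algebra $A$. It
follows that $\theta^2:V\to A$ is a derivation. As $\theta$ is a
derivation, this means that
$$Y_\E(\theta(u),z)\theta(v)=0\quad\mbox{for all }u,v\in V.$$
Take $u=v=\omega$, so that $\theta(\omega)=2\omega+tL(-1)\omega$. By
(\ref{eA}), the coefficient of $t^0$ is
$$2\left(2+z\frac{d}{dz}\right)Y(\omega,z)\omega
=-2\sum_{n\in\Z}nL(n)\omega\,z^{-n-2}.$$
Therefore $L(-1)\omega=0$, and $4\omega=L(1)L(-1)\omega=0$. This is a
contradiction.
\end{proof}

\begin{coro}
The conjecture of Huang and Qi is false. For example, (\ref{eHQ}) fails
for the moonshine vertex operator algebra and for the vertex operator
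algebra of any nonzero positive definite even lattice, although all
their weak modules are completely reducible \cite{dlm}.
\end{coro}

\begin{rem}
Setting $\lambda=0$ maps $M$ into $\HH(V,V)$. There $F$ becomes inner,
since $L(0)^2\in\HH(V,V)$. So the class in Theorem \ref{tcounter} does
not come from a nonsplit extension of modules. It appears because $M$
omits the operator that implements $F$. This is why we use the whole of
$\HH(W_1,W_2)$ as coefficients.
\end{rem}

\section{Exchange relations and rigidity}

In this section $V$ is simple, self-dual ($V'\simeq V$) and of CFT type
($V_{(n)}=0$ for $n<0$ and $V_{(0)}=\C\vac$). We show that sufficiently
many copies of a $C_1$-cofinite module with $C_1$-cofinite
contragredient satisfy an exchange relation, and we deduce that such a
module is rigid.

For a module $W$, let $C_1(W)$ be the span of the vectors $u_{-1}w$
with $u\in V$ of positive weight and $w\in W$. It contains $u_{-k}w$
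for all such $u,w$ and all $k\ge1$. Set $d(W)=\dim W/C_1(W)$, and let
$\CC$ be the category of {\em $C_1$-cofinite} modules, namely those
with $d(W)<\infty$. It contains $V$ and is closed under extensions.

The category $\CC$ is braided monoidal, with unit $V$ and tensor
product $\boxtimes$. For $C_2$-cofinite $V$ this is proved in
\cite{hlz} and \cite{h-proj}. In that case $\CC$ contains all modules
and is a finite abelian category, with enough projectives. For general
$V$ it is proved in \cite{h-c1}. Besides the axioms of a braided
monoidal category we use only the following properties. Intertwining
operators may involve logarithms.

\begin{itemize}
\item[(T1)] There is a natural intertwining operator $\Y$ of type
$\binom{W_1\boxtimes W_2}{W_1\;W_2}$ such that $f\mapsto f\circ\Y$
identifies $\Hom_V(W_1\boxtimes W_2,W_3)$ with the space of
intertwining operators of type $\binom{W_3}{W_1\;W_2}$. The homogeneous
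components of the vectors $\Y(w_1,1)w_2$ span $W_1\boxtimes W_2$. In
particular, $\boxtimes$ preserves surjections.
\item[(T2)] Under (T1), the left and right unit isomorphisms correspond
to $v\otimes w\mapsto Y_W(v,x)w$ and
$w\otimes v\mapsto e^{xL(-1)}Y_W(v,-x)w$.
\end{itemize}

The first inequality below goes back to Nahm \cite{nahm} (see also
\cite{mi-c1}). We include the short proof.

\begin{lem}\label{lgrowth}
For $W_1,W_2,W$ in $\CC$ we have
$d(W_1\boxtimes W_2)\le d(W_1)d(W_2)$ and $\dim\Hom_V(W,V)\le d(W)$.
\end{lem}

\begin{proof}
For $\phi\in(W_1\boxtimes W_2)'$ set
$g_\phi(w_1,w_2)=\langle\phi,\Y(w_1,1)w_2\rangle$. By the commutator
formula, the $\phi$ with $g_\phi=0$ form a submodule. It is graded, so
it is zero by (T1). If $\phi$ annihilates $C_1(W_1\boxtimes W_2)$ and
$\wt u>0$, the iterate and commutator formulas give
\begin{align*}
g_\phi(u_{-1}w_1,w_2)&=\sum_{j\ge0}g_\phi(w_1,u_jw_2),\\
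g_\phi(w_1,u_{-1}w_2)&=-\sum_{j\ge0}(-1)^jg_\phi(u_jw_1,w_2).
\end{align*}
In both identities the total weight is smaller on the right. By
induction, $g_\phi$ is determined by its restriction to
$P_1\times P_2$, where $P_i$ is a graded complement of $C_1(W_i)$. This
proves the first inequality.

Let $\pi$ be the projection of $V$ onto $V_{(0)}$. It annihilates
$C_1(V)$, so $\pi f$ annihilates $C_1(W)$ for $f\in\Hom_V(W,V)$. If
$f\ne0$, then $f$ is onto and $\pi f\ne0$. This proves the second
inequality.
\end{proof}

Fix a module $X$ such that $X$ and $Z=X'$ belong to $\CC$. Since
$V\simeq V'$, the symmetries of intertwining operators \cite{hlz} give
isomorphisms, natural in $N\in\CC$,
\begin{equation}\label{edual}
\Hom_V(X\boxtimes N,V)\simeq\Hom_V(N,Z),\qquad
\Hom_V(N\boxtimes Z,V)\simeq\Hom_V(N,X).
\end{equation}
Let $e:X\boxtimes Z\to V$ correspond to $1_Z$. By naturality,
\begin{equation}\label{euniv}
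\mbox{each $X\boxtimes N\to V$ equals $e(1_X\boxtimes p)$
for a unique $p:N\to Z$.}
\end{equation}
From now on we suppress associativity and unit isomorphisms. We write
$X^n$ for tensor powers, and $c_{N,N'}:N\boxtimes N'\to N'\boxtimes N$
for the braiding of two objects $N,N'$.

\begin{prop}\label{pexchange}
There exist $R\in\CC$ and homomorphisms $\epsilon:R\to V$ and
$\eta:R\to Z\boxtimes X$, with $\epsilon\ne0$, such that
\begin{equation}\label{ezig}
(e\boxtimes1_X)(1_X\boxtimes\eta)=1_X\boxtimes\epsilon.
\end{equation}
\end{prop}

\begin{proof}
Set $K_n=\Hom_V(X^n\boxtimes Z^n,V)$. Then $\dim K_0=1$, and
$\dim K_n\le(d(X)d(Z))^n$ by Lemma \ref{lgrowth}. Since $n!$ grows
faster than this bound, there is $n\ge1$ with
$\dim K_n<n\dim K_{n-1}$. Put $R=X^{n-1}\boxtimes Z^{n-1}$. Then
$K_{n-1}=\Hom_V(R,V)$, and $K_n\simeq\Hom_V(X\boxtimes R,X)$ by
(\ref{edual}).

On any tensor product beginning with $X^i$, let
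$c_i=c_{X^{i-1},X}\boxtimes1$ be the isomorphism that moves the $i$-th
factor to the front. By the choice of $n$, there are
$\beta_1,\dots,\beta_n\in K_{n-1}$, not all zero, satisfying the
exchange relation
\begin{equation}\label{eexchange}
\sum_{i=1}^n(1_X\boxtimes\beta_i)\,c_i=0
\quad\mbox{in }\Hom_V(X\boxtimes R,X).
\end{equation}
Let $k$ be the least index with $\beta_k\ne0$, and set
$\epsilon=\beta_k$. Then
\begin{equation}\label{esolve}
1_X\boxtimes\epsilon=-\sum_{i>k}(1_X\boxtimes\beta_i)\,c_ic_k^{-1}.
\end{equation}

Let $i>k$. The map $c_k$ involves only the first $i-1$ factors. So
naturality of the braiding and the hexagon axiom give
$$c_ic_k^{-1}=(1_X\boxtimes c_k^{-1})\,c_i
=(1_X\boxtimes c_k^{-1})(c_{X,X}\boxtimes1)(1_X\boxtimes c_{i-1}).$$
Write $R=X\boxtimes N$ with $N=X^{n-2}\boxtimes Z^{n-1}$. By
(\ref{euniv}), $\beta_ic_k^{-1}=e(1_X\boxtimes p_i)$ for some
$p_i:N\to Z$. Set
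$$\eta_i=c_{Z,X}^{-1}(1_X\boxtimes p_i)\,c_{i-1}:\ R\to Z\boxtimes X.$$
Using the hexagon axiom and naturality once more, we obtain
\begin{align*}
(1_X\boxtimes\beta_i)\,c_ic_k^{-1}
&=(1_X\boxtimes e)(c_{X,X}\boxtimes1_Z)(1_X\boxtimes c_{Z,X})
(1_X\boxtimes\eta_i)\\
&=(1_X\boxtimes e)\,c_{X\boxtimes Z,X}\,(1_X\boxtimes\eta_i)\\
&=(e\boxtimes1_X)(1_X\boxtimes\eta_i).
\end{align*}
Thus (\ref{esolve}) is (\ref{ezig}) with $\eta=-\sum_{i>k}\eta_i$.
\end{proof}

The map $\epsilon$ is onto because $V$ is simple, but it need not
split. We show that $\eta$ nevertheless descends to $V$.

\begin{thm}\label{trigid}
Let $V$ be a simple self-dual vertex operator algebra of CFT type, and
let $X$ be a module such that $X$ and $Z=X'$ are $C_1$-cofinite. Then
there is a homomorphism $j:V\to Z\boxtimes X$ with
\begin{equation}\label{erigid}
(e\boxtimes1_X)(1_X\boxtimes j)=1_X,\qquad
(1_Z\boxtimes e)(j\boxtimes1_Z)=1_Z.
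\end{equation}
Thus $X$ is a rigid object of the braided category $\CC$, with dual
$X'$.
\end{thm}

\begin{proof}
Take $R,\epsilon,\eta$ from Proposition \ref{pexchange}. We first claim
that
\begin{equation}\label{ezag}
(1_Z\boxtimes e)(\eta\boxtimes1_Z)=\epsilon\boxtimes1_Z.
\end{equation}
By the uniqueness in (\ref{euniv}), it is enough to compare the images
of the two sides under $p\mapsto e(1_X\boxtimes p)$. These images are
$(e\boxtimes e)(1_X\boxtimes\eta\boxtimes1_Z)$ and
$e(1_X\boxtimes\epsilon\boxtimes1_Z)$, which agree by (\ref{ezig}).

Now consider
$$(1_Z\boxtimes e\boxtimes1_X)(\eta\boxtimes\eta):\
R\boxtimes R\to Z\boxtimes X.$$
It equals $\eta\boxtimes\epsilon$ by (\ref{ezig}), and it equals
$\epsilon\boxtimes\eta$ by (\ref{ezag}). In view of (T1) and (T2), we
have
$$Y_{Z\boxtimes X}(\epsilon(a),x)\eta(b)
=e^{xL(-1)}Y_{Z\boxtimes X}(\epsilon(b),-x)\eta(a)
\quad\mbox{for }a,b\in R.$$
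Choose $a$ with $\epsilon(a)=\vac$. We find that $\eta(b)=0$ whenever
$\epsilon(b)=0$. Hence $\eta=j\epsilon$ for a homomorphism
$j:V\to Z\boxtimes X$. Substitute this into (\ref{ezig}) and
(\ref{ezag}). As $1_X\boxtimes\epsilon$ and $\epsilon\boxtimes1_Z$ are
onto, we may cancel them, and we get (\ref{erigid}).
\end{proof}

\begin{coro}\label{cmodular}
Let $V$ be simple, self-dual, $C_2$-cofinite and of CFT type. Then the
category of $V$-modules is rigid. It is a factorizable finite ribbon
category, and its projective objects are injective.
\end{coro}

\begin{proof}
All modules lie in $\CC$, so Theorem \ref{trigid} gives rigidity. McRae
\cite{mcrae} proved that for such $V$ the module category is a
factorizable finite ribbon category provided that it is rigid.
Projective objects of a finite tensor category are injective \cite{eo}.
\end{proof}

\section{Extensions and criteria for rationality}

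In this section we use rigidity to split every extension by a local
formal vertex operator. This gives the analogue of (\ref{eHoch}), from
which we derive criteria for rationality.

\begin{thm}\label{text}
Let $V$ be a simple self-dual vertex operator algebra of CFT type. Let
$W_1,W_2$ be modules such that $W_1$, $W_1'$ and $W_2$ are
$C_1$-cofinite. Then (\ref{emap}) is an isomorphism
$$H^1(V,\HH(W_1,W_2))\simeq\Ext^1_V(W_1,W_2).$$
Furthermore, every class contains a derivation $F$ such that all
$F(v)(x)$ are local with the vertex operators of $V$.
\end{thm}

\begin{proof}
Let $0\to W_2\to U\xrightarrow{p}W_1\to0$ be exact, so that $U\in\CC$.
Theorem \ref{trigid} with $X=W_1'$ gives $e:W_1'\boxtimes W_1\to V$ and
$j:V\to W_1\boxtimes W_1'$ such that
$(1\boxtimes e)(j\boxtimes1)=1_{W_1}$. Put $N=U\boxtimes W_1'$. Let
$\Y_1$ and $\Y_0$ be the intertwining operators corresponding to
$$1_U\boxtimes e:N\boxtimes W_1\to U,\qquad
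1_{W_1}\boxtimes e:(W_1\boxtimes W_1')\boxtimes W_1\to W_1.$$
As $p\boxtimes1$ is onto, there is $a\in N_{[0]}$ with
$(p\boxtimes1)a=j(\vac)$. By naturality and (T2),
\begin{equation}\label{elift}
p\,\Y_1(a,x)=\Y_0(j(\vac),x)=Y_{W_1}(\vac,x)=1_{W_1}.
\end{equation}

For $b\in N$, let $\sigma(b,x)\in\Hom(W_1,U((x)))$ be the part of
$\Y_1(b,x)$ with integral powers of $x$ and no logarithm. The
commutator formula for $\Y_1$ gives, for $v\in V$,
\begin{equation}\label{ecomm}
Y_U(v,y)\sigma(b,x)-\sigma(b,x)Y_{W_1}(v,y)
=\sum_{i\ge0}\sigma(v_ib,x)\frac1{i!}
\left(\frac{\partial}{\partial x}\right)^i
y^{-1}\delta\left(\frac xy\right).
\end{equation}
The sum is finite, so each $\sigma(b,x)$ is local with the vertex
operators of $V$.

Let $s=\Res_xx^{-1}\sigma(a,x)$. This map from $W_1$ to $U$ preserves
weights, and $ps=1$ by (\ref{elift}). Hence
$$F(v)(y)=Y_U(v,y)s-sY_{W_1}(v,y)$$
lies in $\Hom(W_1,W_2((y)))$ and has weight $\wt v$. By (\ref{ecomm}),
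$$F(v)(y)=\sum_{i\ge0}\frac{(-1)^i}{i!}
\left(\frac{d}{dy}\right)^i\left(y^{-1}\sigma(v_ia,y)\right).$$
Locality is preserved by differentiation and by multiplication by
$y^{-1}$. So on $W_1\oplus W_2$ the operators $F(v)(y)$ and the vertex
operators of $V$ are pairwise local. By Theorem \ref{tLi} (d), $F$
takes values in $\HH(W_1,W_2)$.

If we identify $U$ with $W_1\oplus W_2$ by means of $s$, its module
structure becomes $Y_{W_1\oplus W_2}+F$. By Proposition
\ref{pinjective}, $F$ is a derivation and $U\simeq U_F$. Thus the
injective map (\ref{emap}) is onto.
\end{proof}

To pass to coefficients in modules we need one more construction, valid
for any $V$. It is an infinitesimal form of Li's operator $\Delta(h,x)$
from \cite{li-delta} (cf.\ Proposition 1.9 of \cite{ek}). We shall use
the fact \cite{li-form} that a vector of a module annihilated by
$L(-1)$ is the image of $\vac$ under a homomorphism from $V$. In
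particular, such a vector has weight zero.

\begin{lem}\label{lcasimir}
Let $W$ be a module with integral weights such that $\Ext^1_V(V,W)=0$.
If $w\in W_{[1]}$ and $w_0V=0$, then $w\in L(-1)W$.
\end{lem}

\begin{proof}
We work in the vertex algebra $V\oplus W$. For $i\ge1$ put
$\ell_i(x)=(-1)^{i-1}x^{-i}/i$, and set
$Q(x)=\sum_{i\ge1}\ell_i(x)w_i$. We have
$\sum_{n\ge i}\binom ni\ell_n(x)z^{n-i}=\ell_i(x+z)$. Since $w_0V=0$,
the commutator formula gives
$$Q(x)Y(u,z)v=Y(Q(x+z)u,z)v+Y(u,z)Q(x)v\quad\mbox{for }u,v\in V.$$
Define $F(v)(x)=Y(Q(x)v,x)\in\Hom(V,W((x)))$. This operator has weight
$\wt v$ and is local with the vertex operators of $V$, so it lies in
$\HH(V,W)$. The last identity and (\ref{escalar}) show that $F$ is a
derivation.

In the extension $U_F$ of $V$ by $W$, the operator $L(-1)$ sends $\vac$
to
$$\bar w=\Res_xe^{xL(-1)}Q(x)\omega
=\sum_{i\ge1}\frac{(-1)^{i-1}}{i!}L(-1)^{i-1}w_i\omega.$$
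By skew symmetry and $w_0\omega=0$, we have
$L(-1)\bar w=\omega_0w=L(-1)w$. As $\bar w-w$ has weight one, it is
zero. By assumption $U_F$ splits, so there is $b\in W$ with
$L(-1)(\vac-b)=0$ in $U_F$. This says that $w=L(-1)b$.
\end{proof}

We can now give the criteria announced in the introduction.

\begin{thm}\label{tcriterion}
Let $V$ be simple, self-dual, $C_2$-cofinite and of CFT type. The
following conditions are equivalent:
\begin{itemize}
\item[(i)] $V$ is rational;
\item[(ii)] $H^1(V,\HH(W_1,W_2))=0$ for all irreducible modules
$W_1,W_2$;
\item[(iii)] for every module $W$ with integral weights, each
$w\in W_{[1]}$ with $w_0V=0$ lies in $L(-1)W$.
\end{itemize}
Furthermore, these conditions hold if $H^1(V,W)=Z^1(V,W)$ for every
module $W$ with integral weights.
\end{thm}

\begin{proof}
Every weak $V$-module is a sum of modules (\cite{abd}, \cite{mi-mod}),
and modules have finite length. So (i) holds if and only if $\CC$ is
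semisimple, and the equivalence of (i) and (ii) follows from Theorem
\ref{text}. By Lemma \ref{lcasimir}, (i) implies (iii). The part of a
module with integral weights is a direct summand, so all modules chosen
below may be taken with integral weights.

Assume (iii). Take an exact sequence $0\to K\to P\to V\to0$ with $P$
projective, and lift $\vac$ to $a\in P_{[0]}$. Then $L(-1)a\in K_{[1]}$
and $(L(-1)a)_0=0$. So $L(-1)a=L(-1)b$ for some $b\in K$, and
$\vac\mapsto a-b$ splits the sequence. Thus $V$ is projective. For any
module $X$, Theorem \ref{trigid} shows that
$\Hom_V(X,\cdot\,)\simeq\Hom_V(V,\cdot\boxtimes X')$, and this functor
preserves surjections. Hence every module is projective, and (i) holds.

Finally, assume that $H^1(V,W)=Z^1(V,W)$ for all modules with integral
weights. We verify (iii). Let $w\in W_{[1]}$ with $w_0V=0$. Take an
exact sequence $0\to K\to P\to W\to0$ with $P$ projective, and lift $w$
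to $a\in P_{[1]}$. Then $a_0$ is a derivation from $V$ to $K$, so
$a_0=b_0$ on $V$ for some $b\in K_{[1]}$. By Corollary \ref{cmodular},
$\Ext^1_V(V,P)=0$. Lemma \ref{lcasimir} now gives $a-b\in L(-1)P$, and
therefore $w\in L(-1)W$.
\end{proof}

\begin{rem}
By the last assertion, every nonrational $V$ in Theorem
\ref{tcriterion} has a derivation into one of its modules that is not a
zero mode. We make no claim here about the converse of that assertion.
\end{rem}

\end{document}
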